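# Lifting invariants and strong approximation for surface groups of large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $d\ge2$. We prove that in every sufficiently large genus, with a bound independent of $m$, a lifting invariant classifies the mapping class group orbits of surjections from the surface group onto $\mathrm{SL}_d(\mathbb Z/m)$. The same holds uniformly for all finite groups of bounded rank. It follows that mapping class groups of large genus are residually alternating.

## 1. Introduction

Let $\pi_g$ be the fundamental group of a closed oriented surface of genus $g$, and let $\mathrm{Mod}_g=\mathrm{Out}^+(\pi_g)$. For a finite group $G$, the orbits of $\mathrm{Aut}^+(\pi_g)$ on the set $\mathrm{Epi}(\pi_g,G)$ of surjections are the components of the moduli space of connected unramified $G$-covers of genus $g$ curves. Lifting the surface relation to a central extension gives an invariant of orbits, $\ell\in H_2(G)=H_2(G;\mathbb Z)$.

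**Problem (strong approximation).** In a fixed genus, does $\ell$ classify the orbits for all the groups $\mathrm{SL}_d(\mathbb Z/m)$ at once? In particular, is the action on $\mathrm{Epi}(\pi_g,\mathrm{SL}_2(\mathbb F_p))$ transitive for all primes $p\geq5$?

### Previous results

* Livingston [Li] proved that $\ell$ is a complete invariant after adding trivial handles. Dunfield and Thurston [DT] deduced that it is complete when $g$ is large **depending on $G$**. Their argument finds trivial handles by pigeonhole once $g>|G|$. Catanese–Lönne–Perroni and Samperton extended this to branched covers.
* Classifications in a fixed genus are known for special solvable families, such as cyclic groups (Nielsen) and abelian and metacyclic groups (Edmonds).
* For the once-punctured torus, Bourgain–Gamburd–Sarnak together with W. Chen proved transitivity on the nonzero points of the Markoff surface modulo all large primes.
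* For free groups, Gilman proved transitivity for $\mathrm{PSL}_2(\mathbb F_p)$ and obtained alternating or symmetric quotients of $\mathrm{Out}(F_n)$. Avni and Garion treated simple groups of bounded Lie rank. These proofs multiply one generator by an arbitrary word in the others, a move that is not generally available for surfaces.
* Quantum representations give simple quotients of Lie type of $\mathrm{Mod}_g$ (Masbaum–Reid, Funar) and characteristic ones of $\pi_g$ (Funar–Lochak). Each fixed nonabelian simple group gives alternating quotients of $\mathrm{Mod}_g$ for large $g$ [DT], but this does not give infinitely many in any one genus.

To my knowledge, the Problem was open in every genus $g\ge2$, even for $\mathrm{SL}_2(\mathbb F_p)$. This account and the references are from memory.

### New results

**Theorem A.** For each $d\ge2$ there is $g(d)$ such that, for all $g\ge g(d)$ and **all** $m\geq 2$, the invariant $\ell$ is a bijection
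$$\mathrm{Epi}(\pi_g,\mathrm{SL}_d(\mathbb Z/m))/\mathrm{Aut}^+(\pi_g)\longrightarrow H_2(\mathrm{SL}_d(\mathbb Z/m)).$$
If $\gcd(m,6)=1$, there is one orbit, and every such surjection lifts to a surjection onto $\mathrm{SL}_d(\mathbb Z)$.

The *rank* of a finite group is the least $r$ such that every subgroup is generated by $r$ elements.

**Theorem B.** For each $r$ there is $g_0(r)$ such that the following hold for every finite group $G$ of rank at most $r$ and every $g\ge g_0(r)$.

1. Every homomorphism $\pi_g\to G$ is trivial on some embedded one-holed torus.
2. The invariant $\ell$ is a bijection from the set of orbits on $\mathrm{Epi}(\pi_g,G)$ to $H_2(G)$.

**Theorem C.** There is an absolute constant $g_*$ such that for every $g\ge g_*$:

1. Every nontrivial element of $\mathrm{Mod}_g$ survives in quotients $A_n$ with $n$ arbitrarily large.
2. Every nontrivial element of $\pi_g$ survives in quotients $A_n$ with characteristic kernel and $n$ arbitrarily large.
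3. For infinitely many $n$ there are at least three orbits on $\mathrm{Epi}(\pi_g,A_n)$, although $H_2(A_n)=\mathbb Z/2$.

Thus the Problem has a positive answer in all large genera, while its analogue for alternating groups has a negative one. I do not compute the constants or settle small genus. The proofs use the classification of finite simple groups (CFSG).

### Method

We follow the strategy of Fried [F] for 3-cycle covers of the sphere. He coalesces entries until a trivial piece splits off, moves product-one blocks freely, and shows that only the lifting invariant remains. Here the trivial piece is a handle.

The main new step is to produce such a handle in a genus independent of $|G|$. We consider a simple loop whose image has maximal order, an idea suggested by the work of Bourgain–Gamburd–Sarnak. Traces bound the number of values of simple loops by a fixed power of this order. Growth of product sets violates that bound unless simple loops take every value.

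## 2. Handles and moves

Throughout, $G$ is finite and $[a,b]=aba^{-1}b^{-1}$. A *handle* is a pair $(a,b)\in G^2$. A *tuple* of genus $|x|=g$ is a string $x=(a_1,b_1)\cdots(a_g,b_g)$, and a *block* is a substring of consecutive handles. Write $\langle x\rangle$ for the subgroup generated by the entries, and put $c(x)=\prod[a_i,b_i]$. We call $x$ *product-one* if $c(x)=1$. The *trivial handle* is $e=(1,1)$.

Tuples are homomorphisms to $G$ from the free group $F$ on $\alpha_1,\beta_1,\dots,\alpha_g,\beta_g$. Let $\Gamma_g$ be the group of automorphisms of $F$ fixing $\partial=\prod[\alpha_i,\beta_i]$. This is the mapping class group of a genus $g$ surface with one boundary component. We use three standard facts [FM]:

* $\Gamma_g$ surjects onto $\mathrm{Aut}^+(\pi_g)$.
* $\Gamma_g$ is generated by elements involving at most two adjacent handles, namely the Humphries twists.
* $\Gamma_g$ is perfect for $g\ge3$.

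Write $x\sim y$ for tuples in the same $\Gamma_g$-orbit. Equivalence preserves $\langle x\rangle$ and $c(x)$, and may be applied within any block. The orbits on $\mathrm{Epi}(\pi_g,G)$ are the classes of product-one generating tuples.

The following substitutions are invertible and fix $\partial$:
$$(a,b)\sim(ab,b),\qquad (a,b)\sim(a,ba),\tag{1}$$
$$xy\sim\big(c(x)\,y\,c(x)^{-1}\big)\,x,\qquad xy\sim y\,\big(c(y)^{-1}x\,c(y)\big),\tag{2}$$
$$(a,b)(u,v)\sim(at,\,t^{-1}bt)(t^{-1}ut,\,vt),\qquad t=b^{-1}u.\tag{3}$$
In (2), conjugation is entrywise. For (3), note that $[a,b][u,v]=(aba^{-1})\,t\,(vu^{-1}v^{-1})$ and that all three factors are preserved.

By (2), a block can be moved unchanged to any position, at the cost of conjugating the handles it passes. A product-one block can be moved without changing anything else, as in Fried's Blocks Lemma. Applying (1) and then (3) gives the *coalescing move*
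$$(a,b)(u,v)\sim(au,\,t^{-1}bt)(t^{-1}ut,\,vt).\tag{4}$$

Let $X(x)\subseteq \langle x\rangle$ be the set of first entries of tuples equivalent to $x$.

**Lemma 2.1.**

(a) $X(xy)\supseteq X(x)\cup X(y)\cup X(x)X(y)$.

(b) $X(x)$ contains a generating set of $\langle x\rangle$ of size at most $2|x|$.

(c) $|X((a,b))|\ge\operatorname{ord}(a)$.

(d) Let $u_i\in X(y_i)$ for $0\le i\le s$. Then $y_s\cdots y_1y_0$ is equivalent to a tuple having $s+1$ handles whose first entries are conjugate to the products $u_i\cdots u_1u_0$, $0\le i\le s$.

*Proof.* (a) Either block can be moved unchanged to the front. For the product, make the two chosen elements the first entries of their blocks. Bring those two handles to the front unchanged and apply (4).

(b) By (a) and (1), $X(x)$ contains every $a_i$ and $a_ib_i$.

(c) By (1), $(a,b)\sim(a,ba)\sim(b^{-1},ba)$. Also $(a,b)\sim(a,ba^j)$. So every $(ba^j)^{-1}$ lies in $X((a,b))$.

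(d) Bring handles with first entries $u_s,\dots,u_0$ to the front, in this order. Apply (4) to adjacent pairs from right to left. ∎

Call a handle $(a,1)$ *free*. Free handles play the role of the Harbater–Mumford pairs in [F]. By (1), $(1,b)\sim(b,1)$.

**Lemma 2.2 (refilling).** If $h\in\langle y\rangle$, then $(a,1)y\sim(ah,1)y$. In particular, if the other handles generate $G$, a free handle can be replaced by any free handle.

*Proof.* Let $u\in X(y)$, and change $y$ so that it starts with $(u,v)$. By (4) and (1),
$$(a,1)(u,v)\sim(au,1)(u,vu)\sim(au,1)(u,v).$$
Now change $y$ back. The elements $u$ generate the finite group $\langle y\rangle$. ∎

Let $N(G)$ be the least $N\ge2$ such that every tuple of genus $N$ in $G$, generating or not, is equivalent to one containing $e$. By repetition, every tuple of genus $g\ge N$ is then equivalent to some $y\,e^{g-N+1}$.

**Lemma 2.3.**

(a) $N(G)\le |G|(|G|+1)$.

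(b) $N(G)\le N(K)+N(G/K)$ for $K\trianglelefteq G$.

(c) If $G$ is solvable of rank at most $r\ (\ge1)$, then $N(G)$ is bounded in terms of $r$.

*Proof.* (a) In a block $y$ of $|G|$ handles, two of the products $a_1\cdots a_i$, $0\le i\le |G|$, coincide. So $1\in X(y)$, and $y$ is equivalent to a block with a free handle. Among $|G|+1$ such blocks, two give the same free handle. Lemma 2.2 makes one of these trivial.

(b) First produce $N(K)$ consecutive handles that are trivial modulo $K$. Then work within that block.

(c) In a cyclic group, the Euclidean algorithm and (1) make any handle free. The Euclidean algorithm and Lemma 2.2 then make one of two free handles trivial. So cyclic groups have $N=2$, and by (b) abelian groups of rank at most $r$ have $N\le2r$.

We prove the same bound for nilpotent $G$ by induction on $|G|$. Let $|x|=2r$. We may assume that $x$ generates $G$ and that $G$ is nonabelian. Choose a central subgroup $Z\le[G,G]$ of prime order. Induction for $G/Z$ gives $x\sim hy$ with $h$ a handle in $Z$, and we may make $h$ free. Since $[G,G]$ lies in the Frattini subgroup, $y$ generates $G$. Lemma 2.2 gives $x\sim ey$.

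Finally let $G$ be solvable. Its chief factors are vector spaces of dimension at most $r$. By Zassenhaus's theorem, solvable linear groups of degree at most $r$ have derived length at most some $z=z(r)$. So $G^{(z)}$ centralizes every chief factor and is nilpotent. By (b), $N(G)\le2r(z+1)$. ∎

## 3. From trivial handles to classification

Write $G=\mathcal F/\mathcal R$ with $\mathcal F$ free, and put $\widehat G=[\mathcal F,\mathcal F]/[\mathcal F,\mathcal R]$. Hopf's formula gives a central extension
$$1\to H_2(G)\to\widehat G\to[G,G]\to1.$$
For perfect $G$ this is the universal central extension. The *lifting invariant* of a tuple is
$$\ell(x)=\prod[\tilde a_i,\tilde b_i]\in\widehat G,$$
where the tildes denote arbitrary lifts to $\mathcal F/[\mathcal F,\mathcal R]$. It is independent of the lifts, multiplicative under concatenation, and $\Gamma_g$-invariant. For product-one $x$, it is the image in $H_2(G)$ of the fundamental class of the surface.

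Write $x\approx y$ if $xe^i\sim ye^j$ for some $i,j$. We use the following result.

**Livingston's theorem** ([Li]; see also [DT, §6]). Product-one generating tuples $x,y$ with $\ell(x)=\ell(y)$ satisfy $x\approx y$.

The next lemma is an elementary relative of the connectivity arguments used in homological stability, for example by Putman for partial Torelli groups.

**Lemma 3.1 (cancellation).** If $ye\sim y'e$ and $|ye|\ge5N(G)$, then $y\sim y'$.

*Proof.* Put $N=N(G)$ and let $|x|\ge5N$. A *reduction* of $x$ is obtained by choosing a block $A$ of at most $N$ handles with $A\sim A'e$, and replacing $A$ by $A'$. Every block of exactly $N$ handles admits a reduction.

Reductions in disjoint blocks are equivalent. Indeed, if $x=uAvBw$, then
$$uA'vBw\sim uA'vB'ew\sim uA'evB'w\sim uAvB'w.$$
The complement of any two blocks of length at most $N$ has at least $3N$ handles, in at most three intervals. So it contains a block of length $N$. Hence all reductions of $x$ lie in one class $\delta(x)$.

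Suppose $x'$ is obtained from $x$ by a move on two adjacent handles. Reduce both tuples in the same way in a block avoiding those handles. The results differ by that same move, so $\delta(x')=\delta(x)$. Such moves generate the mapping class group, so $\delta$ is constant on orbits. Finally, $\delta(ye)$ is the class of $y$. ∎

**Proposition 3.2.** For $g\ge5N(G)$, the map $\ell$ is a bijection from the classes of generating tuples of genus $g$ to $\widehat G$.

*Proof.* Let $w$ be a generating tuple of free handles, so $\ell(w)=1$. Every element of $\widehat G$ is a product of commutators of lifts, so it equals $\ell(xw)$ for some $x$. Splitting off or adding trivial handles brings the genus to $g$. This proves surjectivity.

Suppose $x,y$ generate $G$ and $\ell(x)=\ell(y)$. Let $\bar y$ be $y$ with its entries in reverse order, so $\ell(\bar y)=\ell(y)^{-1}$. Livingston's theorem gives $x\bar y\approx w\approx\bar yy$. With Lemma 2.2, this yields
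$$x\approx xw\approx x\bar yy\approx wy\approx y.$$
If both have genus $g$, repeated use of Lemma 3.1 gives $x\sim y$. ∎

## 4. Coalescing in simple groups of Lie type

In this section $T$ is a finite simple group of Lie type, of Lie rank at most $R$ and characteristic $p$. A nontrivial composition factor of the adjoint module embeds $T$ as an irreducible subgroup of $\mathrm{GL}_d(\overline{\mathbb F}_p)$, with $d\ge2$ bounded in terms of $R$.

We use three published results.

**(P) Product theorem** [BGT, PS]. There are $c_0,\varepsilon_0>0$, depending only on $R$, such that every symmetric generating set $E\ni1$ of $T$ satisfies $E^3=T$ or $|E^3|\ge c_0|E|^{1+\varepsilon_0}$.

**(Q) Quasirandomness** (Gowers's argument with the Landazuri–Seitz bounds; see [NP]). There is $\eta=\eta(R)\in(0,1)$ such that $ABC=T$ whenever $|A|,|B|,|C|\ge|T|^{1-\eta}$.

**(S) Small products** [T, Theorem 4.6]. Let $A,B$ be subsets of a group with $|A|=|B|=M$ and $|AB|\le KM$, where $K\ge2$. Then there are a symmetric set $H\ni1$ and a set $Y$ with
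$$|H|\le K^{O(1)}M,\quad |Y|\le K^{O(1)},\quad H^2\subseteq HY,\quad A\subseteq YH,\quad B\subseteq HY.$$
The implied constants are absolute.

**Lemma 4.1.** Given $R$ and $\sigma$, there are $\varepsilon>0$ and $M_0\geq 2$ with the following property. If $S$ generates $T$, $|S|\le\sigma$, and $|A|,|B|\ge M\ge M_0$, then
$$|A(S\cup\{1\})B|\ge\min\big(M^{1+\varepsilon},|T|^{1-\eta}\big).$$

*Proof.* Rounding $M$ up and passing to subsets, assume $|A|=|B|=M$. Suppose the conclusion fails. Then $M<|T|^{1-\eta}$, and $|AsB|\le KM$ for all $s\in S\cup\{1\}$, where $K=M^\varepsilon$. We take $M_0$ large enough that $K\ge2$. Write $\lesssim$ for an inequality up to a factor $K^{O(1)}$.

Take $H$ from (S). Some left translate of $A$ meets $H$ in a set $A_0$ with $|A_0|\gtrsim M$. Likewise some right translate of $B$ meets $H$ in a set $B_0$ with $|B_0|\gtrsim M$. We have $|A_0sB_0|\le KM$.

Ruzsa's inequality $|U|\,|VW|\le|VU^{-1}|\,|UW|$ gives
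$$|HsB_0|\le\frac{|HA_0^{-1}|\,|A_0sB_0|}{|A_0|}\lesssim M,\qquad
|HsH|\le\frac{|HsB_0|\,|B_0^{-1}H|}{|B_0|}\lesssim M.$$
By inversion, the second bound holds for every $s\in S'=S\cup S^{-1}\cup\{1\}$. For any set $V$, the same inequality gives
$$|VHsH|\le\frac{|VH^2|\,|HsH|}{|H|}\lesssim|VH|.$$
Hence $|Hs_1Hs_2Hs_3H|\lesssim M$ for all $s_1,s_2,s_3\in S'$.

These sets cover $E^3$, where $E=H\cup S'$ generates $T$. So for an absolute constant $C>0$,
$$|E|\ge M^{1-C\varepsilon},\qquad |E^3|\le(2\sigma+1)^3M^{1+C\varepsilon}.$$
Choose $\varepsilon$ so that
$$(1-C\varepsilon)(1+\varepsilon_0)>1+2C\varepsilon,\qquad(1+2C\varepsilon)(1-\eta)<1.$$
For $M_0$ large, we get $|E^3|\le M^{1+2C\varepsilon}<|T|$ and $|E^3|<c_0|E|^{1+\varepsilon_0}$. This contradicts (P). ∎

Fix $L\ge1$. Call a tuple $x$ in $T$ *robust* if, in every tuple equivalent to $x$, every block of $L$ handles generates $T$. Put $D=d^2(d+1)$.

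The next lemma turns one large set of values into many handles of large order. It is essential that the exponent $D$ does not depend on the number of handles.

**Lemma 4.2 (spreading).** Let $x$ be robust and let $z$ be a block of a tuple equivalent to $x$. Let $s\geq1$ be an integer and $k\ge1$ a real number. Suppose
$$|x|\ge|z|+sLd^2,\qquad |X(z)|>d^{2s}k^D.$$
Then $x$ is equivalent to a tuple with $s$ handles whose first entries have order greater than $k$.

*Proof.* We first show that $X(y)$ spans the matrix algebra for any block $y$ of genus $Ld^2$ in a tuple equivalent to $x$. Split $y$ into blocks $v_1,\dots,v_{d^2}$ of genus $L$, and let $U_i$ be the span of $X(v_1\cdots v_i)$. Then
$$U_{i+1}\supseteq U_i+U_iX(v_{i+1}).$$
If $U_{i+1}=U_i$, then $U_i$ is stable under right multiplication by $T$. It contains an invertible matrix, so by Burnside's theorem it is the whole algebra. Thus the dimensions increase strictly until they reach $d^2$.

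Move $z$ unchanged to the right end, and write $x\sim x'y_s\cdots y_1z$ with $|y_i|=Ld^2$. Choose a basis $W_i\subseteq X(y_i)$ of the matrix algebra.

Call $u\in X(z)$ *bad* if there are $i\le s$ and $w_1\in W_1,\dots,w_{i-1}\in W_{i-1}$ such that all the elements
$$w\,w_{i-1}\cdots w_1u\qquad(w\in W_i)$$
have order at most $k$.

Matrices of order $j$ have at most $j^d$ possible traces. So matrices of order at most $k$ have at most $k^{d+1}$ possible traces. For fixed $i,w_1,\dots,w_{i-1}$, the traces of the $d^2$ displayed elements determine $u$, since the trace form is nondegenerate. The number of bad elements is therefore at most
$$\sum_{i=1}^s d^{2(i-1)}k^{D}\le d^{2s}k^D.$$

Choose $u$ that is not bad. We can then choose $w_1,\dots,w_s$ successively so that every $w_i\cdots w_1u$ has order greater than $k$. Apply Lemma 2.1(d). ∎

**Proposition 4.3.** There is $g_1(R,L)$ such that every robust tuple $x$ of genus at least $g_1(R,L)$ is equivalent to one containing $e$.

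*Proof.* It suffices to prove $X(x)=T$. For then $x\sim(1,b)y\sim(b,1)y$, where $y$ generates $T$ by robustness, and Lemma 2.2 applies.

Take $\varepsilon,M_0$ from Lemma 4.1 with $\sigma=2L$. Choose $j$ with $(1+\varepsilon)^j\ge2D(D+1)$, and put
$$s=3\cdot2^j,\qquad \mu_0=\max(d^{4s},M_0^{2D}).$$
Fix an integer $n_0>d^2\mu_0^D$. All these constants are bounded in terms of $R$ and $L$. Assume
$$|x|\ge n_0L+s(L+1)+(s+1)Ld^2.$$

Let $\mu$ be the largest order of an element of $X(x)$. Apply Lemma 4.2 with one handle and $k=\mu$. By maximality of $\mu$,
$$|X(z)|\le d^2\mu^D\tag{5}$$
for every block $z$ of a tuple equivalent to $x$ with $|z|\le|x|-Ld^2$.

*Case 1: $\mu\le\mu_0$.* Take consecutive blocks $y_1,\dots,y_{n_0}$ of genus $L$, and put $X_i=X(y_1\cdots y_i)$. By (5), these nested nonempty sets cannot all be distinct, so $X_{i+1}=X_i$ for some $i$. Then $X_i$ is stable under right multiplication by the generating set $X(y_{i+1})$. Hence $X_i=T$.

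*Case 2: $\mu>\mu_0$.* Put $k=\mu^{1/(2D)}$, so $k\ge M_0$. By Lemma 2.1(c), some tuple equivalent to $x$ has a handle $z$ with
$$|X(z)|\ge\mu>d^{2s}k^D.$$
Lemma 4.2 gives $s$ handles whose first entries have order greater than $k$. Rearranging handles by (2) preserves these orders. So
$$x\sim h_1y_1h_2y_2\cdots h_sy_s\,x',$$
where each $h_i$ is a handle with $|X(h_i)|>k$, and $|y_i|=L$.

Call the $h_i$ blocks of level $0$. Form the blocks of level $i+1$ by grouping those of level $i$ into successive pairs $z,z'$ and taking $zyz'$, where $y$ is the block of $L$ handles between them. By Lemma 2.1,
$$X(zyz')\supseteq X(z)(S\cup\{1\})X(z')$$
for a generating set $S$ of $T$ with $|S|\le2L$. By Lemma 4.1 and induction, each block $z$ of level $i$ satisfies
$$|X(z)|\ge\min\big(k^{(1+\varepsilon)^i},|T|^{1-\eta}\big).$$

There are three blocks of level $j$, and
$$k^{(1+\varepsilon)^j}\ge\mu^{D+1}>d^2\mu^D.$$
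By (5), each of the three must therefore satisfy $|X(z)|\ge|T|^{1-\eta}$. Now (Q) and Lemma 2.1(a) give $X(x)=T$. ∎

## 5. Proof of Theorem B

By Proposition 3.2, both parts follow from the next result.

**Theorem 5.1.** $N(G)$ is bounded in terms of the rank of $G$.

Conversely, the rank is at most $2N(G)$, since a tuple generating any given subgroup can be shortened to genus less than $N(G)$. So bounded rank is exactly the condition for $N$ to be bounded.

*Proof.* Let $G$ have rank at most $r$. Here "bounded" means bounded in terms of $r$. A *section* is a quotient of a subgroup, and sections of $G$ also have rank at most $r$.

By CFSG, a nonabelian simple group of rank at most $r$ either has bounded order, or is of Lie type in some characteristic $p$, with bounded Lie rank and order at most $p^{C(r)}$. Indeed, $A_n$ contains $(\mathbb Z/3)^{\lfloor n/3\rfloor}$, the Weyl group bounds the Lie rank, and root subgroups bound the degree of the field.

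Let $\lambda(G)$ be the greatest length of a sequence $S_1,S_2,\dots$ of nonabelian simple groups in which $S_1$ is a section of $G$ and each $S_{i+1}$ is a proper section of $S_i$.

*Step 1: $\lambda(G)$ is bounded.* A sequence in which $S_1$ has bounded order has bounded length. Otherwise $S_1\le\mathrm{GL}_d(\overline{\mathbb F}_p)$ with $d$ bounded and $|S_1|\le p^{C(r)}$. By Larsen–Pink [LP, Theorem 0.2], every nonabelian simple section of $S_1$ has order at most some $J(d)$ or is of Lie type in characteristic $p$.

If $S_i$ is of the second kind, it contains an element of order $p$. It acts faithfully on the cosets of any proper subgroup, so such a subgroup has index at least $p$. Hence $|S_{i+1}|\le|S_i|/p$. The sequence therefore has length at most $C(r)+J(d)$.

We now bound $N(G)$ in terms of $r$ and $\lambda$, for all $G$ with $\lambda(G)\le\lambda$, by induction on $\lambda$. The case $\lambda=0$ is Lemma 2.3(c).

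*Step 2: $G$ is nonabelian simple.* By Lemma 2.3(a), we may assume that $G$ is of Lie type with bounded Lie rank $R$. Every proper subgroup $H$ has $\lambda(H)<\lambda$. By induction, there is $L=L(r,\lambda)$ with $N(H)\le L$ for all such $H$.

If a tuple is not robust, some equivalent tuple has $L$ consecutive handles in a proper subgroup, and these yield a trivial handle. If it is robust and has genus at least $g_1(R,L)$, Proposition 4.3 yields one. This bounds $N(G)$.

*Step 3: $G$ is arbitrary.* Let $G_1$ be the solvable radical, and let $G_2/G_1=T_1\times\dots\times T_k$ be the socle of $G/G_1$. The $T_i$ are nonabelian simple, so they have even order, and hence $k\le r$. Step 2 bounds each $N(T_i)$.

Let $G_3$ be the kernel of the permutation action of $G$ on the factors $T_i$. Then $|G/G_3|\le r!$. The group $G_3/G_2$ embeds in $\prod\mathrm{Out}(T_i)$, which is solvable by CFSG. Lemma 2.3 now bounds $N(G)$. ∎

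## 6. Proof of Theorem A

The rank of $\mathrm{SL}_d(\mathbb Z/m)$ grows with the number of primes dividing $m$, so one more argument is needed.

**Proposition 6.1.** Let $G=G_0\times P_1\times\dots\times P_n$ be generated by $r$ elements. Suppose every factor has rank at most $r$ and $H_1(P_i)=H_2(P_i)=0$. Then, for all $g$ above a bound depending only on $r$, the map $\ell$ is a bijection from the orbits on $\mathrm{Epi}(\pi_g,G)$ to $H_2(G)=H_2(G_0)$.

*Proof.* Let $N$ bound $N(\cdot)$ on groups of rank at most $2r$, and take $g\ge6N+3r$. Choose generators $s_1,\dots,s_r$ of $G$, and put $w=(s_1,1)\cdots(s_r,1)$.

We claim that every product-one generating tuple $x$ of genus $g$ is equivalent to $wz$ for some tuple $z$ in $G_0$. We use induction on $n$. For $n=0$, split off $r$ trivial handles and refill them by Lemma 2.2.

For $n>0$, write $G=G'\times P$ with $P=P_n$, and put $B=G_0\times P$. Let $s_i'$ be the image of $s_i$ in $G'$. The claim for $G'$ gives
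$$x\sim h_1\cdots h_r\,y,$$
where $h_i$ is a handle in $\langle s_i'\rangle\times P$ and $y$ is a tuple in $B$. Reduce $y$ to a block $y_0$ of genus $N$ together with trivial handles. Refilling those handles gives
$$x\sim w\,h_1\cdots h_r\,v\,y_0,$$
where $v$ is a generating tuple of $P$ of genus $g-2r-N\ge5N+r$.

The block $h_rv$ generates $\langle t\rangle\times P$ for some $t\in G'$. This group has rank at most $2r$ and commutator subgroup $P$. Its $H_2$ vanishes by the Künneth formula, so its lifting invariant is just $c$.

Proposition 3.2 for $P$ gives a generating tuple $v'$ of $P$ with $|v'|=|v|$ and $c(v')=c(h_rv)$. The same proposition for $\langle t\rangle\times P$ gives
$$h_rv\sim(t,1)v'.$$
Since $w$ generates $G$, we may replace $(t,1)$ by $e$. Repeat this for $h_{r-1},\dots,h_1$. We obtain $x\sim wy'$, where $y'$ is a product-one tuple in $B$.

After splitting off and refilling $2r$ trivial handles, we may assume that $y'$ generates $B$. Since $H_2(B)=H_2(G_0)$, Proposition 3.2 gives $y'\sim z'w_P$, where $z'$ is a generating tuple of $G_0$ and $w_P$ consists of $r$ free handles generating $P$. Using $w$, replace $w_P$ by $e^r$. This proves the claim.

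By refilling once more, we may assume in the claim that $z$ generates $G_0$. Since $\ell(wz)=\ell(z)$, Proposition 3.2 for $G_0$ gives both injectivity and surjectivity. ∎

To apply this, we need two standard facts.

*The rank of $\mathrm{GL}_d(\mathbb Z/p^k)$ is bounded in terms of $d$ alone.* Rank is subadditive in extensions. The congruence kernel of level $p$ (level $4$ if $p=2$) is a powerful $p$-group on at most $d^2$ generators, so it has rank at most $d^2$ (Lubotzky–Mann). It remains to treat $\mathrm{GL}_d(\mathbb F_p)$. Its Sylow $p$-subgroups have order at most $p^{d^2}$. Its other Sylow subgroups are monomial over $\overline{\mathbb F}_p$, so they have rank at most $d+\log_2d!$. Finally, the rank of a finite group exceeds the largest rank of a Sylow subgroup by at most one (Guralnick, Lucchini).

*For $p\ge5$, the group $\mathrm{SL}_d(\mathbb Z/p^k)$ is perfect and has $H_2=0$.* It is generated by elementary matrices, which are commutators. For $d=2$, the vanishing of $H_2$ is in [B]. For $d\ge3$, the level $p^k$ subgroup of $\mathrm{SL}_d(\mathbb Z)$ is normally generated by $e_{12}(p^k)=[e_{13}(p^k),e_{32}(1)]$ (Mennicke, Bass–Lazard–Serre). By the five-term exact sequence, our $H_2$ is a quotient of $H_2(\mathrm{SL}_d(\mathbb Z))$, which is a $2$-group (Milnor, van der Kallen). Its prime-to-$p$ part equals that of $H_2(\mathrm{SL}_d(\mathbb F_p))$, which is zero (Steinberg).

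Now decompose $\mathrm{SL}_d(\mathbb Z/m)$ by the Chinese remainder theorem, and let $G_0$ be the product of the factors at $2$ and $3$. The whole group is generated by the $d(d-1)$ matrices $e_{ij}(1)$. So Proposition 6.1 applies with $r$ depending only on $d$.

If $\gcd(m,6)=1$, then $H_2=0$ and there is one orbit. It contains the tuple consisting of the free handles $(e_{ij}(1),1)$ and trivial handles. This tuple lifts to a surjection $\pi_g\to\mathrm{SL}_d(\mathbb Z)$, and hence so does every member of its orbit. ∎

## 7. Proof of Theorem C

Let $Q=\mathrm{PSL}_2(\mathbb F_p)$ with $p\ge5$. Then $\widehat Q=\mathrm{SL}_2(\mathbb F_p)$ and $\mathrm{Aut}(Q)=\mathrm{PGL}_2(\mathbb F_p)$. By Dickson's classification, $Q$ has rank $2$, and each proper subgroup is metabelian or has order at most $60$. By Theorem 5.1, we can choose $g_*$ greater than $5N(Q)$ and $5N(Q^4)$ for all $p$. Fix $g\ge g_*$.

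For a $\mathrm{GL}_2(\mathbb F_p)$-conjugacy class $\mathcal C\subset\widehat Q$, put
$$\Omega_{\mathcal C}=\{x\in Q^{2g}:\langle x\rangle=Q,\ \ell(x)\in\mathcal C\}/\mathrm{Aut}(Q).$$
By the Dehn–Nielsen–Baer theorem [FM], $\mathrm{Aut}(\pi_g)$ is the extended mapping class group of the once-punctured surface. Equivalently, it is the group of outer automorphisms of $F$ preserving the conjugacy class of $\partial$ up to inversion. Since $\mathcal C=\mathcal C^{-1}$, it acts on $\Omega_{\mathcal C}$. For $\mathcal C=\{1\}$, the action factors through $\mathrm{Out}(\pi_g)$.

**Lemma 7.1.** We have $|\Omega_{\mathcal C}|\ge|Q|$, and the image of $\mathrm{Aut}^+(\pi_g)$ is $\mathrm{Alt}(\Omega_{\mathcal C})$.

*Proof.* Fix $\zeta\in\mathcal C$. Proposition 3.2 gives a generating tuple $y$ of genus $g-1$ with $\ell(y)=\zeta$. The tuples $(a,1)y$, for $a\in Q$, represent distinct points.

We now follow the method of [DT]. Represent any four distinct points by tuples with invariant $\zeta$. By P. Hall's lemma, surjections onto a nonabelian simple group that are pairwise inequivalent under its automorphisms are jointly surjective. So the four tuples form a generating tuple of $Q^4$, with invariant $(\zeta,\zeta,\zeta,\zeta)$.

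By Proposition 3.2 for $Q^4$, the action is $4$-transitive. By CFSG, a $4$-transitive group of degree greater than $24$ is alternating or symmetric. Since $\Gamma_g$ is perfect, the image is alternating. ∎

**Lemma 7.2.** Let $\phi\ne1$ belong to $\mathrm{Mod}_g$ or to $\mathrm{Aut}^+(\pi_g)$. For infinitely many $p$, it acts nontrivially on some $\Omega_{\mathcal C}$, with $\mathcal C=\{1\}$ in the first case.

*Proof.* Let $\Pi=\pi_g$ in the first case and $\Pi=F$ in the second. Since $g\ge3$, the mapping class $\phi$ acts nontrivially on the Teichmüller space of the closed or once-punctured surface. Points of that space are determined by lengths of closed geodesics [FM]. So there are a lift $\rho:\Pi\to\mathrm{SL}_2(\mathbb R)$ of a Fuchsian representation and an element $\gamma\in\Pi$ with
$$\operatorname{tr}^2\rho(\gamma)\ne\operatorname{tr}^2\rho(\phi\gamma).$$

Let $A$ be the finitely generated ring generated by the matrix entries of $\rho$. After inverting finitely many nonzero elements of $A$, the following persist under every homomorphism from $A$ to a field:

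* the displayed inequality;
* the distinctness in $\mathrm{PSL}_2$ of $61$ chosen elements of $\Pi$;
* the nontriviality in $\mathrm{PSL}_2$ of a chosen element of the second derived subgroup of $\Pi$.

By the Nullstellensatz, the resulting ring maps to a number field. Using completely split primes, it maps to $\mathbb F_p$ for infinitely many $p$.

By Dickson's classification, each resulting map $\Pi\to Q$ is onto. Since $\operatorname{tr}^2$ is $\mathrm{Aut}(Q)$-invariant, $\phi$ moves its class. In the closed case the map lifts to $\mathrm{SL}_2(\mathbb F_p)$, so its lifting invariant is $1$. ∎

Part 1 of Theorem C follows from the two lemmas.

For part 2, identify $\pi_g$ with its group of inner automorphisms, and let $1\ne\phi\in\pi_g$. Choose $\Omega_{\mathcal C}$ by Lemma 7.2. The image of $\pi_g$ is a nontrivial normal subgroup of $\mathrm{Alt}(\Omega_{\mathcal C})$, so it is the whole group. The action extends to $\mathrm{Aut}(\pi_g)$, so its kernel in $\pi_g$ is characteristic. The device of restricting a simple quotient to the inner automorphisms was used, for groups of Lie type, by Funar–Lochak and by Chen–Lubotzky–Tiep.

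For part 3, take $n\ge8$ from part 2, and let $s_1,s_2$ generate $A_n$. Consider the product-one generating tuples
$$(s_1,1)(s_2,1)\,e^{g-2},\qquad (s_1,1)(s_2,1)\big((12)(34),(13)(24)\big)\,e^{g-3}.$$
Their invariants are $+1$ and $-1$, because the Klein four-group lifts to the quaternion group in the spin cover of $A_n$. Both kill $\alpha_g$. A characteristic subgroup containing $\alpha_g$ contains every nonseparating simple loop, and so equals $\pi_g$. Thus neither kernel is characteristic, and the surjection from part 2 lies in a third orbit. ∎
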